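\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Levy}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Fractional conservation laws with measurable kernels]
{Uniqueness and non-uniqueness of entropy solutions for fractional
conservation laws with measurable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider one-dimensional scalar conservation laws with a symmetric,
uniformly elliptic nonlocal diffusion of order $\alpha\in(0,2)$ whose kernel
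is merely measurable. Entropy solutions are unique for all such kernels and
all $C^2$ fluxes if and only if $\alpha\ge1$. For the Burgers flux, uniqueness
fails when $1/2<\alpha<1$ and holds again when $\alpha<1/2$. The
counterexamples start from smooth data, are H\"older continuous, and satisfy
every entropy inequality as an equality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks whether the entropy condition still selects a single solution
of a fractional conservation law when the medium is heterogeneous. The problem is
\begin{equation}\label{eq}
 \partial_tu+\partial_xf(u)=\Levy[u]\quad\text{in }Q_T:=(0,T)\times\T,
 \qquad u(0,\cdot)=u_0\in L^\infty(\T),
\end{equation}
where $\T=\R/\mathbb Z$ and $f\in C^2(\R)$. Formally,
\[
 \Levy[u](t,x)=\int_\T\bigl(u(t,y)-u(t,x)\bigr)
 \frac{k(t,x,y)}{|x-y|^{1+\alpha}}\,dy,\qquad 0<\alpha<2,
\]
with $|x-y|$ the distance on $\T$. The coefficient $k$ is measurable and satisfies
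\begin{equation}\label{ell}
 k(t,x,y)=k(t,y,x),\qquad 0<\lambda\le k(t,x,y)\le\Lambda<\infty.
\end{equation}
Writing $Du=u(x)-u(y)$, we define $\Levy$ through the form
\[
 \cE_t(u,\phi)=-\langle\Levy[u],\phi\rangle
 :=\frac12\iint_{\T^2}Du\,D\phi\,\frac{k(t,x,y)}{|x-y|^{1+\alpha}}\,dx\,dy,
 \qquad u,\phi\in H^{\alpha/2}(\T).
\]
These operators are the nonlocal counterparts of divergence form operators
with bounded measurable coefficients. The periodic fractional Laplacian is one
of them.

For the fractional Laplacian, \eqref{eq} is well understood. Solutions of the
fractal Burgers equation, $f(u)=u^2/2$, are smooth if $\alpha\ge1$ and may
form shocks if $\alpha<1$ \cite{ADV,DGV,KNS}. In the latter range weak
solutions need not be unique \cite{AA}, but Alibaud \cite{Al} showed that an
entropy condition of Kru\v{z}kov type \cite{Kr} restores uniqueness. His theorem
was extended to pure jump L\'evy operators by Karlsen and Ulusoy \cite{KU}, and
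to degenerate nonlinear diffusions by Cifani and Jakobsen \cite{CJ}. Later work
covers $L^1$ data \cite{AAO} and bounded domains \cite{AEJM}. In all these
results the operator is translation invariant, so that in the doubling of
variables the two solutions can be compared along the same jumps.

Kernels of class \eqref{ell} have a theory of their own. It includes estimates
of De Giorgi--Nash--Moser type \cite{CCV,FK}, also with critical drifts
\cite{NNSW}. In the absence of convection, and for time-independent kernels, de
Pablo, Quir\'os and Rodr\'iguez \cite{PQR} and del Teso, Endal and Jakobsen
\cite{TEJ} proved uniqueness even for degenerate nonlinear diffusion. To our
knowledge it has remained open whether uniqueness persists when a measurable
kernel and a nonlinear flux are present together. The examples of
non-uniqueness closest to this question are of a different nature: the extra
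solution in \cite{AA} contains an inadmissible shock, and the multiple entropy
solutions found in \cite{GSV} for $x$-dependent fluxes rely on unboundedness.

We show that uniqueness persists for all $C^2$ fluxes exactly when
$\alpha\ge1$. For the Burgers equation the answer is not monotone in $\alpha$:
uniqueness holds for $\alpha<1/2$, fails for $1/2<\alpha<1$, and holds for
$\alpha\ge1$. Section \ref{sec:main} contains the definition of solutions and
the precise statements. Existence is proved in Section \ref{sec:ex},
uniqueness in Section \ref{sec:un}, and non-uniqueness in Sections
\ref{sec:non} and \ref{sec:aut}.

\section{Notion of solution and main results}\label{sec:main}

For $\eta\in C^2(\R)$ we denote by $q$ an entropy flux, $q'=\eta'f'$.

\begin{definition}\label{def}
An entropy solution of \eqref{eq} is a function
$u\in L^\infty(Q_T)\cap L^2(0,T;H^{\alpha/2}(\T))$ such that
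\begin{equation}\label{ent}
 \iint_{Q_T}\bigl(\eta(u)\partial_t\varphi+q(u)\partial_x\varphi\bigr)\,dx\,dt
 +\int_\T\eta(u_0)\varphi(0,x)\,dx
 \ge\int_0^T\cE_t\bigl(u,\eta'(u)\varphi\bigr)\,dt
\end{equation}
for all convex $\eta\in C^2(\R)$ and all
$0\le\varphi\in C_c^\infty([0,T)\times\T)$.
\end{definition}

No dissipation has been discarded in \eqref{ent}. Indeed, with
\[
 B(x,y)=\eta(u(y))-\eta(u(x))-\eta'(u(x))(u(y)-u(x))\ge0,
\]
we have the pointwise identity
\begin{equation}\label{breg}
 Du\,D\bigl(\eta'(u)\varphi\bigr)
 =D\eta(u)\,D\varphi+B(x,y)\varphi(x)+B(y,x)\varphi(y).
\end{equation}
The last two terms give the fractional dissipation measure of \cite{KU}. For
translation invariant kernels, \eqref{ent} is therefore the entropy condition of
\cite{KU}, which is equivalent to that of \cite{Al,CJ}; see \cite{AAO}.

We begin with the positive result.

\begin{theorem}\label{th1}
Assume \eqref{ell} and $f\in C^2(\R)$. For every $u_0\in L^\infty(\T)$ there is
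an entropy solution of \eqref{eq}. Suppose in addition that
\begin{enumerate}
\item[(i)] $1\le\alpha<2$, or
\item[(ii)] $0<\alpha<1/2$ and $f(u)=u^2/2$.
\end{enumerate}
Then any two entropy solutions $u,v$ with data $u_0,v_0$ satisfy
\begin{equation}\label{contr}
 \norm{u(t)-v(t)}_{L^1(\T)}\le\norm{u_0-v_0}_{L^1(\T)}
 \quad\text{for a.e. }t\in(0,T).
\end{equation}
\end{theorem}

The main result shows that the thresholds $1$ and $1/2$ cannot be moved.

\begin{theorem}\label{th2}
Consider either of the following cases:
\begin{enumerate}
\item[(B)] $1/2<\alpha<1$, $f(u)=u^2/2$, and $\beta=1-\alpha$;
\item[(F)] $0<\alpha<1$ and the integer $m\ge2$ are arbitrary,
$\beta=\min\{\alpha/2,(1-\alpha)/m\}$, and $f\in C^m_c(\R)$ is the flux
constructed in \eqref{flux} below.
\end{enumerate}
There exist $T>0$, a coefficient $k$ satisfying \eqref{ell}, a datum
$u_0\in C^\infty(\T)$, and two entropy solutions
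$u^\pm\in C^\beta([0,T]\times\T)$ of \eqref{eq} such that
\[
 u^+=u^-\in C^\infty\ \text{ on }[0,T/2)\times\T,\qquad
 u^+(t)\ne u^-(t)\ \text{ for every }t\in(T/2,T].
\]
Both satisfy \eqref{ent} with equality for every $\eta\in C^2(\R)$.
\end{theorem}

Since $u^\pm$ are continuous, no admissibility condition on shocks can
exclude either of them. The exponent $1-\alpha$ in (B) is the scale invariant
one, cf.~\cite{Si}. The kernel in Theorem \ref{th2} depends on time. This can be
avoided if a smooth source $S$ is allowed; in that case
$\iint S\eta'(u)\varphi$ is added to the left side of \eqref{ent}.

\begin{theorem}\label{th3}
In case {\rm(F)} there exist a time-independent $k$ satisfying \eqref{ell},
$S\in C^\infty(\T)$, and $u_0\in C^\beta(\T)$ such that, for every $T>0$,
the equation $\partial_tu+\partial_xf(u)=\Levy[u]+S(x)$ has at least two
entropy solutions with datum $u_0$.
\end{theorem}

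We do not decide the case $\alpha=1/2$ for the Burgers flux, and we do not
try to optimize the ratio $\Lambda/\lambda$ in the examples.

\section{Proof of Theorem \ref{th1} (existence)}\label{sec:ex}

We use vanishing viscosity. Modify $f$ outside
$[-\norm{u_0}_\infty,\norm{u_0}_\infty]$ so that it is globally Lipschitz.
Since $\cE_t$ is bounded and nonnegative on $H^1$, the Galerkin method gives a
solution of
\begin{equation}\label{visc}
 \partial_tu_\nu+\partial_xf(u_\nu)=\Levy[u_\nu]+\nu\partial_x^2u_\nu,
 \qquad u_\nu(0)=u_0,
\end{equation}
with $u_\nu\in L^2(0,T;H^1)$ and $\partial_tu_\nu\in L^2(0,T;H^{-1})$. Testing
with $(\pm u_\nu-\norm{u_0}_\infty)^+$ gives $|u_\nu|\le\norm{u_0}_\infty$.
Testing with $u_\nu$ bounds $u_\nu$ in $L^2(0,T;H^{\alpha/2})$ and
$\sqrt\nu\,\partial_xu_\nu$ in $L^2(Q_T)$, and hence $\partial_tu_\nu$ in
$L^2(0,T;H^{-1})$. By the Aubin--Lions lemma, a subsequence converges as
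$\nu\to0$ to some $u$, a.e.\ and weakly in $L^2(0,T;H^{\alpha/2})$.

Now test \eqref{visc} with $\eta'(u_\nu)\varphi$, drop the term
$\nu\eta''(u_\nu)|\partial_xu_\nu|^2\varphi\ge0$, and use \eqref{breg}. The term
$\int\cE_t(\eta(u_\nu),\varphi)\,dt$ passes to the limit by weak convergence,
and Fatou's lemma applies to the terms containing $B$. This gives \eqref{ent}.

\section{Proof of Theorem \ref{th1} (uniqueness)}\label{sec:un}

Taking $\eta(u)=\pm u$ shows that an entropy solution is a weak solution.
Taking $\eta(u)=u^2$ gives $\norm{u(t)}_2\le\norm{u_0}_2$ for a.e.~$t$. Together
these imply $u(t)\to u_0$ in $L^2$ as $t\to0$ outside a null set.

\subsection{The case $\alpha\ge1$}
Here $f(u)\in L^2(0,T;H^{1/2})$, so $\partial_tu\in L^2(0,T;H^{-\alpha/2})$,
and likewise for $v$. Put $w=u-v$ and write $f(u)-f(v)=cw$, where
\[
 c=\int_0^1f'(v+rw)\,dr\in L^\infty(Q_T)\cap L^2(0,T;H^{1/2}).
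\]
Let $\eta_\delta(w)=(w^2+\delta^2)^{1/2}$ and
$j_\delta(w)=w\eta_\delta'(w)-\eta_\delta(w)=-\delta^2/\eta_\delta(w)$. The identity
\[
 \langle\partial_x(cw),\eta_\delta'(w)\rangle
 =\langle\partial_xc,j_\delta(w)\rangle
\]
holds for smooth functions, and by mollification for $c,w\in L^\infty\cap H^{1/2}$.
Since $\cE_t(w,\eta_\delta'(w))\ge0$, the chain rule in time yields
\[
 \int_\T\eta_\delta(w(t))\,dx\le\int_\T\eta_\delta(w(0))\,dx
 +C\norm{c}_{L^2H^{1/2}}\norm{j_\delta(w)}_{L^2H^{1/2}}.
\]
We have $|j_\delta|\le\delta$ and $|j_\delta'|\le1$. By dominated convergence in
the Gagliardo seminorm, the last norm tends to $0$ with $\delta$. This proves
\eqref{contr}.

\subsection{The Burgers flux with $\alpha<1/2$}
We first show that $\Levy[u]$ is integrable. To do so we compare $u$ with its
Galilean transforms by doubling the variables. The use of a symmetry to obtain
regularity is in the spirit of \cite{BC}, and the splitting of the kernel comes
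from \cite{Al}. For related estimates with a given source, see \cite{GL}. Set
\[
 \omega_t(h)=\int_\T|u(t,x+h)-u(t,x)|\,dx,\qquad
 \omega(h)=\int_0^T\omega_t(h)\,dt.
\]

\begin{lemma}\label{boot}
If $\omega(h)\le C|h|^\sigma$ for some $\sigma\in(0,\alpha)$, then
$\omega(h)\le C'|h|^{\sigma/(\sigma+\alpha)}$.
\end{lemma}

\begin{proof}
Let $r>0$ be small, and let $\eta$ be convex with $|\eta'|\le1$. Using
\eqref{breg} for $|x-y|\le r$, we get
\begin{multline}\label{split}
 \cE_t(u,\eta'(u)\varphi)\ge
 -\frac\Lambda2\iint_{|x-y|\le r}\frac{|Du|\,|D\varphi|}{|x-y|^{1+\alpha}}\,dx\,dy\\
 -\Lambda\iint_{|x-y|>r}\frac{|Du|\,\varphi(x)}{|x-y|^{1+\alpha}}\,dx\,dy.
\end{multline}
The right side does not involve $\eta$. By approximation, \eqref{ent} with this
lower bound therefore holds for $\eta=(\pm(\cdot-c))^+$.

Fix $e>0$ and $t_1$, and write $u=u(t,x)$, $\bar u=u(s,y)$. The function
$\eta=(\bar u-u-e)^+$ is an entropy in $u$ with flux $\frac12(u+\bar u-e)\eta$,
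and an entropy in $\bar u$ with flux $\frac12(u+\bar u+e)\eta$. In both entropy
inequalities use the test function
\[
 \varrho_\nu(t-s)\,\psi(t)\,\varrho_r\bigl(y-x-e(t-t_1)\bigr),
 \qquad 0\le\psi\in C_c^\infty(0,T),
\]
where $\varrho_\nu,\varrho_r$ are standard mollifiers on $\R$ and $\T$.
Integrate in the remaining variables and add. On the left side the terms
containing $\varrho_r'$ cancel. On the right side use \eqref{split} and
$\norm{\varrho_r(\cdot+z)-\varrho_r}_1\le C|z|/r$. Letting $\nu\to0$, we obtain
$Z'\le CR$ in $\mathcal D'(0,T)$, where
\begin{align*}
 Z(t)&=\iint\bigl(u(t,y)-u(t,x)-e\bigr)^+\varrho_r\bigl(y-x-e(t-t_1)\bigr)\,dx\,dy,\\
 R(t)&=\int_\T\omega_t(z)\min\{1,|z|/r\}\,|z|^{-1-\alpha}\,dz.
\end{align*}
By hypothesis, $\int_0^TR\,dt\le Cr^{\sigma-\alpha}$.

Let $t_1$ and $t_2=t_1+\tau$ be Lebesgue points of $t\mapsto u(t)\in L^1$, and put
$h=e\tau$. Then $Z(t_1)\le\int\omega_{t_1}\varrho_r$. Since increments of $u(t_2)$
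have mean zero, also
$Z(t_2)\ge\frac12\omega_{t_2}(h)-e-\int\omega_{t_2}\varrho_r$. Integrating
$Z(t_2)\le Z(t_1)+C\int_{t_1}^{t_2}R$ over $t_1\in(0,T-\tau)$ gives
\[
 \omega(h)\le C\bigl(\tau+h/\tau+r^\sigma+\tau r^{\sigma-\alpha}\bigr).
\]
For small $h>0$, choose $r=h^{1/(\sigma+\alpha)}$ and $\tau=r^\alpha$.
\end{proof}

Let $\sigma_*$ be the supremum of the exponents $\sigma\le1$ for which
$\omega(h)=O(|h|^\sigma)$. Definition \ref{def} gives $\sigma_*\ge\alpha/2$. If
$\sigma_*\le\alpha$, then Lemma \ref{boot} gives
$\sigma_*\ge\sigma_*/(\sigma_*+\alpha)$, that is, $\sigma_*\ge1-\alpha>\alpha$,
a contradiction. Hence $\sigma_*>\alpha$ and
\[
 \int_0^T\!\!\iint|Du|\,|x-y|^{-1-\alpha}\,dx\,dy\,dt<\infty.
\]
It follows that $\Levy[u]\in L^1(Q_T)$ and
$\cE_t(u,\phi)=-\int\Levy[u]\phi\,dx$ for bounded $\phi$. The same is true for $v$.

Thus $u$ and $v$ are Kru\v{z}kov solutions of the Burgers equation with the
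integrable sources $\Levy[u]$ and $\Levy[v]$. The classical doubling argument
\cite{Kr} gives, with $w=u-v$,
\[
 \norm{w(t)}_1\le\norm{w(0)}_1+\int_0^t\!\!\int_\T\varsigma\,\Levy[w]\,dx\,ds.
\]
Here $\varsigma$ is a weak-$*$ limit of the averages of $\sgn(u(t,x)-v(s,y))$
over $(s,y)$ near $(t,x)$. In particular $|\varsigma|\le1$, and
$\varsigma=\sgn w$ a.e.\ on $\{w\ne0\}$. Hence $Dw\,D\varsigma\ge0$, so the last
integral is nonpositive. This proves \eqref{contr}.

\section{Proof of Theorem \ref{th2} (non-uniqueness)}\label{sec:non}

We prescribe the solutions and then look for the kernel. Write
$u^\pm=b\pm\eps w$ and $\Gamma=(b,w)$. The two equations become
$\partial_t\Gamma+\partial_xF(\Gamma)=\Levy[\Gamma]$, where
\[
 F(b,w)=\Bigl(\frac{f(b+\eps w)+f(b-\eps w)}2,\
 \frac{f(b+\eps w)-f(b-\eps w)}{2\eps}\Bigr).
\]
This system is linear in $k$. By the Hahn--Banach theorem, solving it under
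\eqref{ell} reduces to an inequality for the quantity $D\Gamma\cdot D\Phi$,
where $\Phi$ is a test function. This is an infinite-dimensional form of the
duality between stresses and motions of a cable framework \cite{RW}.

The function $\Gamma$ is built on a tree of nested intervals. In the proof of
the inequality, the first component of $\Phi$ on an interval is controlled from
its parent, and the second component from its children. The numbers are
arranged so that both recursions converge.

\subsection{Parameters and flux}
In both cases $0<\beta<\alpha$. Given $\mu\ge2$ and a small $\rho>0$, put
\[
 \kappa=\rho^\beta,\qquad\theta=\kappa\rho^{1-\alpha},\qquad\delta=\kappa/12,
\]
and let $N$ be the least even integer with $N\theta\ge\mu$. Then $N\theta\le2\mu$
and $N\rho\le2\mu\rho^{\alpha-\beta}$. We take $\rho$ so small that
\[
 \rho^\alpha\le\tfrac12,\qquad\kappa\le10^{-4},\qquad N\rho\le10^{-2},
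 \qquad N\theta\kappa<1.
\]
Further parameters $A,\ell,M\ge1$ appear below. The order of choice is
$\mu,\rho,A,\ell,\eps,M$. In this section $C$ denotes absolute constants,
$C_\rho$ may depend on $\alpha,m,\mu,\rho$, and $C_*$ may depend on all
parameters. No constant depends on the time, the cell, or the test function.

For $j=1,\dots,N$ we define levels $b_j(\tau)$ and displacements $d_j(\tau)$. In
case (B), let
\[
 b_j(\tau)=\cos(\tau/\rho+2\pi j/N),\qquad
 d_j(\tau)=\rho\sin(\tau/\rho+2\pi j/N).
\]
In case (F), let $d_j=0$, $n_0=\lceil\kappa^{-1/2}\rceil$, and
$\mathcal B=\{\pm(\frac12+\frac i{2n_0}):1\le i\le n_0\}$. Let
$b_1,\dots,b_{N/2}$ run cyclically through the positive elements of $\mathcal B$,
and set $b_{j+N/2}=-b_j$. In both cases $|b_j|\le1$, $\sum_jb_j=0$, and
\begin{equation}\label{spread}
 \#\{j:|b_j(\tau)-c|\le\kappa\}\le C\sqrt\kappa\,N\qquad\text{for all }c,\tau\in\R.
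\end{equation}
In case (B) this holds because the corresponding phases fill at most two arcs
of length $C\sqrt\kappa$, and $N\ge1/\kappa$.

In case (F), fix $f_0\in C_c^\infty(-\frac14,\frac14)$ with $f_0(v)=v^2/2$ for
$|v|\le\frac18$. Define $f$ by
\begin{equation}\label{flux}
 f(v)=f_0(v)+\theta\sum_{c\in\mathcal B}f\Bigl(\frac{v-c}\kappa\Bigr).
\end{equation}
The points of $\mathcal B$ are more than $6\kappa$ apart, and
$\theta\kappa^{-m}<1$. So the right side is a contraction on the $C^m$ functions
supported in $[-2,2]$, with norm $\norm{f^{(m)}}_\infty$. Its fixed point satisfies
\begin{equation}\label{fself}
 f(v)=v^2/2\quad(|v|\le\tfrac18),\qquad
 f(b_j+\kappa v)=\theta f(v)\quad(|v|\le4).
\end{equation}

\subsection{The profile}
Let $U_i=(\frac i7,\frac{i+1}7)$, $0\le i\le6$. The profile has three parts.

First, fix $h\in C_c^\infty(U_1)$ with $|h|\le3$, $\int h=0$, and $h=\pm3$ on
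intervals $P_\pm$.

Second, cut $U_2$ into $N$ equal pieces. Let $0\le\zeta_j\le1$ be translates of
one smooth function, with $\zeta_j$ supported inside the $j$th piece and equal to
$1$ on its middle third. Let $\xi_j(\tau)$ be the midpoint of that piece plus
$d_j(\tau)$. Then $\zeta_j=1$ near the \emph{slot} $S_j=[\xi_j,\xi_j+\rho]$.

Third, fix $\hat p,\hat\chi\in C_c^\infty(0,1)$, both even about $\frac12$, such
that $0\le\hat p\le1$, $\hat p=1$ on some interval, $|\hat\chi|\le1$,
$\hat\chi=1$ on the support of $\hat p$, and $\int\hat\chi=0$. Cut the middle
third $J$ of $U_3$ into $\ell$ equal pieces. On each of them let $p_2$ and
$\chi_0$ be the rescaled copies of $\delta+(1-\delta)\hat p$ and $\hat\chi$.
Outside $J$ let $\chi_0=0$ and $p_2=\delta\psi$, where $\psi\in C_c^\infty(U_3)$
is fixed, $0\le\psi\le1$, and $\psi=1$ near $\bar J$. Put
\[
 p_1(\xi)=-\frac A{p_2(\xi)}\int_0^\xi\chi_0\quad\text{on }J,\qquad
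 p_1=0\quad\text{elsewhere}.
\]
Then $(p_1p_2)'=-A\chi_0$, and $\int p_1=0$ by parity on each piece. Moreover
$|p_1|\le A/(\ell\delta)$ and $|p_1'|\le CA/\delta^2$. Given $A$, we can thus fix
$\ell$ large and then $\eps>0$ small so that
\begin{equation}\label{small}
 |p_1|+\eps\le\tfrac18,\qquad|p_1p_1'|+\eps^2|p_2p_2'|\le1.
\end{equation}
Let a tilde denote translation by $\frac17$, from $U_3$ to $U_4$. Set
$z=p_2-\tilde p_2$ and $\chi=\chi_0-\tilde\chi_0$. Then
\begin{equation}\label{chi}
 \chi=\sgn z\ \text{ on }\{|z|>\delta\},\qquad|\{z=\pm1\}|\ge1/C.
\end{equation}

Finally, fix smooth nondecreasing functions $a_1,a_2$ of $\tau\in\R$, such that
$a_1$ rises from $0$ to $1$ on $[-2,-1]$, $a_2$ rises from $0$ to $1$ on $[1,2]$,
and each is locally constant elsewhere. The profile is
\[
 G(\tau,\xi)=\Bigl(a_1(\tau)\Bigl[h+\sum_jb_j(\tau)\zeta_j+p_1+\tilde p_1\Bigr],\
 a_2(\tau)z\Bigr).
\]
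It has mean zero in $\xi$, and so does
\[
 g:=\partial_\tau G+\partial_\xi F(G).
\]
On $U_3\cup U_4$ we have $F(G)=(\frac12G_1^2+\frac12\eps^2G_2^2,\,G_1G_2)$, by
\eqref{fself} and \eqref{small}. Elsewhere $F(G)=(f(G_1),0)$. Since $a_1=1$
wherever $a_2\neq0$, it follows that
\begin{equation}\label{g}
 |g_1|\le C_\rho,\qquad g_2=a_2'z-Aa_2\chi.
\end{equation}

\subsection{The two solutions}
We work on $|t|\le t_0:=1/(2M)$ and shift time at the end. Put
$\tau_n=\rho^{-\alpha n}t$. A \emph{cell} of generation $n$ is a moving interval
$I=x_I(t)+[0,\rho^n]$ together with a level $c_I(t)$. The root $o$ is $[0,1]$,
with $c_o=0$. The children $I_1,\dots,I_N$ of $I$ are given by
\[
 x_{I_j}=x_I+\rho^n\xi_j(\tau_n),\qquad c_{I_j}=c_I+\kappa^nb_j(\tau_n).
\]
In case (B) we have $\dot x_I=c_I$. In case (F) we have $\dot x_I=0$ and can
iterate \eqref{fself}. In both cases
\begin{equation}\label{gal}
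 f(c_I+\kappa^nv)=f(c_I)+\dot x_I\kappa^nv+\theta^nf(v),\qquad|v|\le4.
\end{equation}
Throughout, $n$ denotes the generation of $I$ and $\xi=\rho^{-n}(x-x_I)$. Let
$h_*=4h(\cdot-\frac47)$, which is supported in $U_5$, and define
\[
 \Gamma=(b,w):=\bigl((1-Mt)h_*,\,0\bigr)+\sum_I\Gamma_I,\qquad
 \Gamma_I(t,x)=\kappa^nG(\tau_n,\xi).
\]

The terms of generation $n$ have disjoint supports. They are bounded by
$C\kappa^n$, and their first derivatives by $C_*\kappa^n\rho^{-n}$. Hence
$\Gamma\in C^\beta([-t_0,t_0]\times\T)$. Since $0<\alpha-\beta<1$, scaling also gives
\begin{equation}\label{int}
 \iint_{\T^2}|D\Gamma|\,|x-y|^{\beta-1-\alpha}\,dx\,dy
 \le C_*\sum_n(N\theta\kappa)^n<\infty.
\end{equation}
Together with the H\"older bound, this shows
$\Gamma\in L^\infty(-t_0,t_0;H^{\alpha/2})$. For $t<0$ the sum is locally finite
and $w=0$. For every $t>0$ we have $w(t)\not\equiv0$. Thus $u^\pm=b\pm\eps w$
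have the properties in the theorem, once we show that they solve the equation.

Let $\Gamma^n$ be the sum truncated after generation $n$. If $\tau_n>-2$, then
$\tau_i>-1$ for $i<n$. So whenever $\Gamma_I(t)\not\equiv0$ and $n\ge1$, we have
$\Gamma^{n-1}=(c_I,0)$ on $I$. By \eqref{gal},
$F(\Gamma^n)-F(\Gamma^{n-1})=\dot x_I\Gamma_I+\theta^nF(G)$ on $I$. Since
$\kappa^n\rho^{-\alpha n}=\theta^n\rho^{-n}$, we conclude that
\begin{equation}\label{force}
 \partial_t\Gamma^l+\partial_xF(\Gamma^l)
 =(g_*,0)+\sum_{I:\,n\le l}\theta^n\rho^{-n}g(\tau_n,\xi),
\end{equation}
where $g_*=-Mh_*+\partial_xf((1-Mt)h_*)$.

For $\Phi\in C^\beta(\T;\R^2)$, put $\phi^I(\xi)=\Phi(x_I+\rho^n\xi)$ and
\[
 \cW_t(\Phi)=W_*+\sum_I\theta^nW_I,\quad
 W_*=-\int_\T g_*\Phi_1\,dx,\quad W_I=-\int_0^1g(\tau_n,\cdot)\cdot\phi^I\,d\xi.
\]
The series converges uniformly in $t$, because $g$ has mean zero, the oscillation
of $\phi^I$ is $O(\kappa^n)$, and $N\theta\kappa<1$.

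\begin{proposition}\label{key}
The parameters can be chosen so that, for some $0<\lambda\le\Lambda<\infty$,
\begin{equation}\label{keyineq}
 \cW_t(\Phi)\ge\frac12\iint_{\T^2}
 \frac{\lambda s^+-\Lambda s^-}{|x-y|^{1+\alpha}}\,dx\,dy,
 \qquad s:=D\Gamma(t)\cdot D\Phi,
\end{equation}
for all $|t|\le t_0$ and $\Phi\in C^\beta(\T;\R^2)$. Here
$s^\pm=\max\{\pm s,0\}$.
\end{proposition}

\subsection{Estimates on one cell}
Fix $t$ and $\Phi$. Call a cell a \emph{leaf} if $\tau_n<-1$, \emph{passive} if
$|\tau_n|\le1$, and \emph{active} if $\tau_n>1$. On descendants of a leaf $G$ and
$g$ vanish, and we discard these cells. The root is passive. The children of an
active cell have $a_1=a_2=1$.

Given $I$, write $\phi=\phi^I$ and
\[
 \gamma(\xi)=\kappa^{-n}\bigl(\Gamma(t,x_I+\rho^n\xi)-(c_I,0)\bigr),
 \qquad\xi\in[0,1].
\]
For a leaf, $\gamma=G$ and $\gamma_2=0$. Otherwise $\gamma$ equals
$(b_j,0)+\kappa\gamma^{I_j}((\xi-\xi_j)/\rho)$ on $S_j$ and equals $G$ outside the
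slots, except that $\gamma=((1-Mt)h_*,0)$ on $U_5$ for the root. Apart from this
exception $|\gamma_1|\le3$. In all cases $|\gamma_1|\le2$ wherever $\gamma_2\ne0$.
In every cell $\gamma_1$ takes the same values on $U_3$ and $U_4$, while
$\gamma_2$ takes opposite values. Summing over $I$ and its descendants gives
\begin{equation}\label{sym}
 \int\gamma_2=\int\gamma_1\gamma_2=0.
\end{equation}
Integrals without a domain are over $[0,1]$, and $(\cdot)_S$ denotes the mean
over $S$. Define
\begin{gather*}
 \sigma(\xi,\xi')=D\gamma\cdot D\phi,\qquad
 e(\xi)=\int\sigma^-(\xi,\xi')\,d\xi',\qquad E_I=\int e,\\
 H_I=\min_{c\in\R}\int_{\{\gamma_2=0\}}|\phi_1-c|,\qquad
 V_I=\int\gamma_2\phi_2,\qquad\Pi_I=a_2(\tau_n)\int\chi\phi_2,\\
 \bar V_I=\frac1N\sum_j|V_{I_j}|,\qquad X_I=|V_I|+\bar V_I+H_I+E_I.
\end{gather*}
Sums over the children of a leaf are zero. We drop the index $I$ when possible.

All these quantities, and $W_I$, are unchanged if we add to $\phi$ a
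\emph{rigid motion} $(c_1-c_3\gamma_2,\,c_2+c_3\gamma_1)$ with constants $c_i$.
This is immediate for $\sigma$ and $H$. For $V$ and $\Pi$ it follows from
\eqref{sym} and the symmetry between $U_3$ and $U_4$. For $W$ we need $\int g=0$,
which we know, and $\int(g_2\gamma_1-g_1\gamma_2)=0$. In the last integral the
contributions of $U_3$ and $U_4$ cancel. Elsewhere $g_2=0$, and $\gamma_2$
vanishes outside the slots. On each slot $g_1$ is constant and $\gamma_2$ has mean
zero. Finally, a rigid motion of $I$ restricts to a rigid motion of each child.

\begin{lemma}\label{cell}
There is an absolute constant $K\ge1$ such that every cell satisfies
\begin{gather}
 |V|\le\Pi+K\bar V+C_\rho(H+E),\label{a}\\
 \sum_jH_{I_j}\le C\sqrt\kappa\,NH+C_\rho E,\label{b}\\
 |W-A\Pi|\le C_\rho X,\label{c}\\
 \iint_\Delta|\sigma|\,|\xi-\xi'|^{-1-\alpha}\,d\xi\,d\xi'\le C_*X.\label{d}
\end{gather}
Here $\Delta$ is the set of pairs not lying in a common slot, or all of
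$[0,1]^2$ for a leaf.
\end{lemma}

\begin{proof}
For a leaf, \eqref{a} and \eqref{b} are trivial. Subtract a constant so that
$\int|\phi_1|=H$. Then \eqref{c} and \eqref{d} follow, since $\gamma_2=g_2=0$,
$\gamma_1$ is Lipschitz, and $\alpha<1$. From now on $I$ is not a leaf.

\smallskip\noindent\emph{Step 1: normalization.}
Since $\gamma=(\pm3,0)$ on $P_\pm$, we may add a rigid motion so that
$(\phi)_{P_\pm}=(\pm y_0,0)$ for some $y_0$. The minimizing constant in the
definition of $H$ is then at most $CH$ in modulus. Hence
\[
 |y_0|+\int_{\{\gamma_2=0\}}|\phi_1|\le CH.
\]
Averaging $\sigma(\xi,\cdot)$ over $P_-$ and over $P_+$ gives
\[
 (3+\gamma_1)(\phi_1+y_0)+\gamma_2\phi_2\ge-Ce,\qquad
 -(3-\gamma_1)(\phi_1-y_0)+\gamma_2\phi_2\ge-Ce.
\]
Where $\gamma_2\ne0$ we have $1\le3\pm\gamma_1\le5$. There we use the first
inequality if $\phi_1\le0$ and the second if $\phi_1>0$. With
$r=C(H+e)+|\phi_1|\mathbf 1_{\{\gamma_2=0\}}\ge e$, we obtain on all of $[0,1]$
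\begin{equation}\label{star}
 |\phi_1|\le\gamma_2\phi_2+r,\qquad
 |\gamma_2\phi_2|\le\gamma_2\phi_2+2r,\qquad\int r\le C(H+E).
\end{equation}
Since $(\gamma_2\phi_2)_{S_j}=\kappa V_{I_j}$, this implies
\begin{equation}\label{korn}
 \int\bigl(|\phi_1|+|\gamma_2\phi_2|\bigr)\le CX,\qquad
 \int_{S_j}|\gamma_2\phi_2|\le\kappa\rho|V_{I_j}|+2\int_{S_j}r.
\end{equation}

\smallskip\noindent\emph{Step 2: control of $\phi_2$ by the children.}
Suppose that $I$ is active. We claim that
\begin{equation}\label{low}
 \int_{\{|\gamma_2|\le\delta\}}|\phi_2|\le C\bar V+C_\rho(H+E).
\end{equation}
It is essential that the first constant is absolute. By \eqref{chi}, the sets
$T_j^\pm=S_j\cap\{\gamma_2=\pm\kappa\}$ have measure at least $\rho/C$. Let
$|\gamma_2(\xi)|\le\delta$. Choose the sign so that $\pm\phi_2(\xi)\ge0$, and let
$\xi'\in T_j^\pm$. From $\sigma\ge-\sigma^-$ and $|D\gamma_1|\le5$ we get
\[
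 (\kappa-\delta)|\phi_2(\xi)|\le(\kappa+\delta)|\phi_2(\xi')|
 +5|\phi_1(\xi)|+5|\phi_1(\xi')|+\sigma^-(\xi,\xi').
\]
By \eqref{star}, $|\phi_1|\le\delta|\phi_2|+r$ at $\xi$, and
$|\phi_1|\le\kappa|\phi_2|+r$ at $\xi'$. As $\delta=\kappa/12$,
\[
 \tfrac12\kappa|\phi_2(\xi)|\le7|\gamma_2\phi_2|(\xi')
 +5r(\xi)+5r(\xi')+\sigma^-(\xi,\xi').
\]
Average over $\xi'\in T_j^\pm$ and use \eqref{korn}. The result is
\[
 |\phi_2(\xi)|\le C|V_{I_j}|+C_\rho\Bigl(r(\xi)+\int r\Bigr).
\]
Averaging over $j$ and integrating in $\xi$ proves \eqref{low}. Together with
\eqref{korn}, it gives
\begin{equation}\label{full}
 \int|\phi|\le C_\rho X\qquad\text{for active cells}.
\end{equation}

\smallskip\noindent\emph{Step 3: proof of \eqref{a}.}
For a passive cell, $\Pi=0$ and $V=\kappa\rho\sum_jV_{I_j}$, so $|V|\le\bar V$.
For an active cell we estimate $\int|\gamma_2\phi_2|$. By \eqref{korn}, the slots
contribute at most $\bar V+2\int r$. Outside the slots $\gamma_2=a_2z$. The set
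$Y=(U_3\cup U_4)\cap\{|z|\le\delta\}$ is covered by \eqref{low}. On
$\{|z|>\delta\}$, \eqref{chi} and \eqref{star} give
$a_2\chi\phi_2=\gamma_2\phi_2/|z|\ge-r/\delta$. Therefore
\[
 \int_{\{|z|>\delta\}}|\gamma_2\phi_2|
 \le\int_{\{|z|>\delta\}}\Bigl(a_2\chi\phi_2+\frac{2r}\delta\Bigr)
 \le\Pi+\int_Y|\phi_2|+C_\rho(H+E).
\]
One more application of \eqref{low} gives \eqref{a}.

\smallskip\noindent\emph{Step 4: proof of \eqref{b}.}
For integers $i$ with $|i|\kappa\le2$, let $y_i'$ be the mean of $\phi_1$ over
$\{\xi\in U_1:|h(\xi)-i\kappa|<\kappa/4\}$. This set has measure at least
$1/C_\rho$. Averaging $\sigma(\xi,\cdot)$ over it, we find that at points where
$\gamma_2=0$,
\begin{equation}\label{order}
 \begin{aligned}
 \phi_1&\le y_i'+C_\rho e&&\text{if }\gamma_1\le(i-\tfrac34)\kappa,\\
 \phi_1&\ge y_i'-C_\rho e&&\text{if }\gamma_1\ge(i+\tfrac34)\kappa.
 \end{aligned}
\end{equation}
It follows that $y_i'\le y_{i+1}'+C_\rho E$. Averaging \eqref{order} over $P_\pm$
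gives $|y_i'|\le CH+C_\rho E$. Hence
\[
 \sum_i|y_{i+1}'-y_i'|\le CH+C_\rho E.
\]
Let $i_j$ be an integer nearest to $b_j/\kappa$. On $S_j$ we have
$|\gamma_1-i_j\kappa|\le\frac72\kappa$, so \eqref{order} yields
$H_{I_j}\le|y_{i_j+5}'-y_{i_j-5}'|+C_\rho E$. By \eqref{spread}, each increment
$|y_{i+1}'-y_i'|$ is used for at most $C\sqrt\kappa\,N$ values of $j$. Summing
over $j$ gives \eqref{b}.

\smallskip\noindent\emph{Step 5: proof of \eqref{c} and \eqref{d}.}
By \eqref{g}, $W-A\Pi=-\int(g_1\phi_1+a_2'z\phi_2)$, and $a_2'=0$ for passive
cells. So \eqref{c} follows from \eqref{korn} and \eqref{full}.

The contribution of the descendants to $\gamma$ is bounded, and it vanishes
within distance $\rho/7$ of the ends of each slot. It therefore vanishes at both
points of any pair in $\Delta$ with $|\xi-\xi'|<\rho/7$. In particular
$|D\gamma|\le C_*|\xi-\xi'|$ on $\Delta$. For active cells, \eqref{d} now follows
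from \eqref{full} and $\alpha<1$.

For a passive cell, $D\gamma_2=0$ on the pairs in $\Delta$ with
$|\xi-\xi'|<\rho/7$. These pairs contribute at most $C_*\int|\phi_1|$. The other
pairs contribute at most $C_\rho\iint|\sigma|$, and by \eqref{sym} and \eqref{korn}
\[
 \iint|\sigma|=\iint\sigma+2E
 =2\int\gamma\cdot\phi-2\int\gamma_1\int\phi_1+2E\le CX.\qedhere
\]
\end{proof}

The recursion \eqref{b} needs a starting value at the root. It is supplied by the
decay of $(1-Mt)h_*$.

\begin{lemma}\label{root}
$W_*\ge(M/C-C_\rho)H_o-CME_o$.
\end{lemma}

\begin{proof}
On $U_5\times U_5$ we have $\sigma=(1-Mt)Dh_*D\Phi_1$, with $1-Mt\ge\frac12$.
Since $\int h_*=0$,
\[
 Z:=\iint_{U_5\times U_5}|Dh_*\,D\Phi_1|\le\frac27\int h_*\Phi_1+4E_o.
\]
Let $y_\pm$ be the means of $\Phi_1$ over the intervals $P_\pm+\frac47$, on which
$h_*=\pm12$. Then $|y_+-y_-|\le CZ$. At each point of $U_5$, $h_*$ differs by at
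least $12$ from one of these two values. Hence $\int_{U_5}|\Phi_1-y_-|\le CZ$.

Outside $U_5$ we have $|\gamma_1|\le3$, while $\pm\gamma_1\ge6$ on
$P_\pm+\frac47$. So $y_--Ce\le\Phi_1\le y_++Ce$ on
$\{\gamma_2=0\}\setminus U_5$. Altogether $H_o\le C(Z+E_o)$, and thus
$\int h_*\Phi_1\ge H_o/C-CE_o$.

The remaining part $\partial_xf((1-Mt)h_*)$ of $g_*$ has mean zero, is supported
in $U_5$, and is bounded by $C_\rho$. It contributes at most $C_\rho H_o$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Write $\Sigma[X]=\sum_I\theta^nX_I$, and similarly for the other quantities. All
these series converge absolutely, since each quantity is $O(\kappa^n)$.

Take $\mu=2K$. Since $N\theta\ge\mu$,
\[
 \Sigma[\bar V]\le\frac1{N\theta}\Sigma[|V|]\le\frac1{2K}\Sigma[|V|].
\]
Summing \eqref{a} therefore gives $\Sigma[|V|]\le2\Sigma[\Pi]+C_\rho\Sigma[H+E]$.
Summing \eqref{b} gives
\[
 \Sigma[H]\le H_o+C\sqrt\kappa\,N\theta\,\Sigma[H]+C_\rho\Sigma[E].
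\]
As $N\theta\le2\mu$, we can fix $\rho$ so that $C\sqrt\kappa\,N\theta\le\frac12$.
Combining the estimates,
\[
 \Sigma[X]\le4\Sigma[\Pi]+C_\rho\bigl(H_o+\Sigma[E]\bigr).
\]
With \eqref{c} this yields
\[
 \cW_t(\Phi)\ge W_*+\Bigl(\frac A4-C_\rho\Bigr)\Sigma[X]
 -AC_\rho\bigl(H_o+\Sigma[E]\bigr).
\]
Fix $A$ so that the coefficient of $\Sigma[X]$ is at least $1$. Fix $\ell$ and
$\eps$ as in \eqref{small}. Then fix $M$ so large that Lemma \ref{root} absorbs
the term $AC_\rho H_o$. We arrive at
\begin{equation}\label{almost}
 \cW_t(\Phi)\ge\Sigma[X]-C_*\Sigma[E].
\end{equation}

It remains to return to the original variables. On $I\times I$ we have
$s=\kappa^n\sigma$, so $\theta^nE_I=\rho^{-n(1+\alpha)}\iint_{I\times I}s^-$. A
pair $x\ne y$ lies in at most one cell of each generation, and only in
generations with $\rho^n\ge|x-y|$. Hence
\[
 \Sigma[E]\le2\iint s^-|x-y|^{-1-\alpha}\,dx\,dy.
\]
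Next, assign each pair to the smallest cell containing it and apply \eqref{d}.
This gives
\[
 \iint|s|\,|x-y|^{-1-\alpha}\,dx\,dy\le C_*\Sigma[X].
\]
For the root we used that $\Gamma$ vanishes on $U_0\cup U_6$, so that the
distances on $\T$ and on $[0,1]$ are comparable where $s\ne0$. Inserting the last
two bounds in \eqref{almost} proves \eqref{keyineq}.\qed

\subsection{The kernel and the entropy equalities}\label{ss:HB}
Let $d\mathfrak m=|x-y|^{-1-\alpha}dx\,dy\,dt$ on $(-t_0,t_0)\times\T^2$. For
$\Phi\in C^\beta([-t_0,t_0]\times\T;\R^2)$, the function
$s_\Phi=D\Gamma\cdot D\Phi$ belongs to $L^1(\mathfrak m)$ by \eqref{int}.
Applying \eqref{keyineq} to $-\Phi(t)$ and integrating in time, we get
\[
 \int\cW_t(\Phi(t))\,dt\le\mathcal P(s_\Phi),\qquad
 \mathcal P(s):=\frac12\int(\Lambda s^+-\lambda s^-)\,d\mathfrak m.
\]
In particular the left side vanishes when $s_\Phi=0$, so it is a linear
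functional of $s_\Phi$. Since $\mathcal P$ is sublinear, the Hahn--Banach theorem
extends it to a functional on $L^1(\mathfrak m)$ dominated by $\mathcal P$. The
extension is bounded, and so has the form $s\mapsto\frac12\int ks\,d\mathfrak m$
with $k\in L^\infty$. Testing with $s=\pm\mathbf 1_S$ shows
$\lambda\le k\le\Lambda$. As each $s_\Phi$ is symmetric in $(x,y)$, we may replace
$k$ by its symmetric part. Thus $k$ satisfies \eqref{ell}, and
\begin{equation}\label{weak}
 \int\cW_t(\Phi(t))\,dt=\int\bigl(\cE_t(b,\Phi_1)+\cE_t(w,\Phi_2)\bigr)\,dt
 \qquad\text{for all }\Phi\in C^\beta.
\end{equation}

Let $u=u^\pm$, $u_l=\Gamma^l\cdot(1,\pm\eps)$, and
$R_l=\partial_tu_l+\partial_xf(u_l)$. By \eqref{force} and $N\theta\ge2$,
\[
 \norm{R_l}_{L^1}\le C_*(N\theta)^l,\qquad\norm{u_l-u}_\infty\le C\kappa^l.
\]
Let $\eta\in C^2$ and $\varphi\in C_c^\infty([-t_0,t_0)\times\T)$. Since $u_l$ is
smooth,
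\begin{multline*}
 \iint\bigl(\eta(u_l)\partial_t\varphi+q(u_l)\partial_x\varphi\bigr)\,dx\,dt
 +\int_\T\bigl(\eta(u_l)\varphi\bigr)(-t_0,x)\,dx\\
 =-\iint R_l\,\eta'(u_l)\varphi\,dx\,dt
 =-\iint R_l\,\eta'(u)\varphi\,dx\,dt+O\bigl((N\theta\kappa)^l\bigr).
\end{multline*}
By \eqref{force}, the right side tends to $\int\cW_t(\Phi(t))\,dt$ as $l\to\infty$,
where $\Phi=\eta'(u)\varphi\,(1,\pm\eps)\in C^\beta$. By \eqref{weak}, this limit
equals $\int\cE_t(u,\eta'(u)\varphi)\,dt$. So both $u^+$ and $u^-$ satisfy
\eqref{ent} with equality, for the same kernel and the same smooth datum
$b(-t_0,\cdot)$. Shifting time by $t_0$ proves Theorem \ref{th2} with $T=2t_0$.

\section{Proof of Theorem \ref{th3} (time-independent kernels)}\label{sec:aut}

In case (F) the cells do not move. Repeat the construction with $(1-Mt)h_*$
replaced by $h_*$, and with $a_1,a_2$ frozen as follows: $a_1=1$ in every cell,
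$a_2=0$ in the root, and $a_2=1$ in all other cells. Put $S=Mh_*$ and
$g_*=-S+\partial_xf(h_*)$. Then $\Gamma$ is independent of time, and
\eqref{force} holds with left side $\partial_xF(\Gamma^l)-(S,0)$.

Regard the root as passive and all other cells as active. The proofs of Lemmas
\ref{cell} and \ref{root} and of Proposition \ref{key} apply unchanged, with the
$\tau$-derivatives equal to zero. The argument of Subsection \ref{ss:HB}, without
the time variable, gives a coefficient $k(x,y)$ satisfying \eqref{ell}. For this
coefficient $u^\pm=b\pm\eps w$ are stationary entropy solutions of the equation
with source $S$. They are distinct and have the same mean.

Let $v_\nu^\pm$ solve \eqref{visc} with source $S$ and data $u^\pm$. As in Section
\ref{sec:ex}, now with the bound $\norm{u^\pm}_\infty+t\norm{S}_\infty$, they
converge along a subsequence to entropy solutions $v^\pm$. The difference
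$d=v_\nu^+-v_\nu^-$ has mean zero. Test its equation with $\eta_\delta'(d)$, where
$\eta_\delta$ is as in Section \ref{sec:un}. The convective term is bounded by
$C\iint|d|\,\eta_\delta''(d)\,|\partial_xd|$, which tends to $0$ with $\delta$ by
dominated convergence. Moreover
\[
 \cE(d,\eta_\delta'(d))\ge\frac\lambda2\iint Dd\,D\eta_\delta'(d)\,dx\,dy
 =\lambda\int_\T d\,\eta_\delta'(d)\,dx.
\]
Letting $\delta\to0$ and then $\nu\to0$, we obtain
\[
 \norm{v^+(t)-v^-(t)}_1\le e^{-\lambda t}\norm{u^+-u^-}_1
 \quad\text{for a.e. }t\in(0,T).
\]
Hence $v^+\ne u^+$ or $v^-\ne u^-$ on $Q_T$. By a diagonal choice of the
subsequence, $v^\pm$ may be taken independent of $T$. One of the two alternatives
then holds for arbitrarily small $T$, and so for every $T$. The corresponding
datum has two entropy solutions.\qed

\end{document}
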